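\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sym}{Sym}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
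\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\title[The cone conjecture without fibrations]{Morrison's cone conjecture for Calabi--Yau manifolds without fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Morrison's conjecture on the nef cone for every Calabi--Yau manifold, of any dimension and any Picard number, that is not birational to a fibre space with fibres of Kodaira dimension zero. No assumption is made on its automorphisms, flops or divisorial contractions. We deduce the nef cone conjecture for finite quotients of products of such manifolds with abelian and symplectic varieties.

The proof uses no Torelli theorem. It produces polarizations of bounded volume near each nef class of volume zero, by comparing Seshadri constants with the second Chern characters of modifications of the cotangent bundle.
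\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
The Beauville--Bogomolov theorem builds manifolds with trivial canonical class out of three kinds of factors. For abelian and hyperk\"ahler factors, Hodge theory supplies enough automorphisms to control the nef cone. Nothing of the sort is available for the third kind, which is our subject.

\begin{definition}
A \emph{Calabi--Yau manifold} is a smooth complex projective variety $X$ of dimension $n\ge3$ with $K_X\equiv0$ and $H^1(X,\cO_X)=H^2(X,\cO_X)=0$. It is \emph{fibred} if it has a rational fibration $X\dashrightarrow W$ with $0<\dim W<n$ whose general fibre has Kodaira dimension zero. Otherwise it is \emph{unfibred}.
\end{definition}

Let $\Nef^+(X)$ be the convex hull of the rational nef classes, and let $\Aut^*(X)$ be the image of $\Aut(X)$ in $\mathrm{GL}(N^1(X))$.

\begin{conjecture}[Morrison \cite{Mor}]\label{conj}
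The action of $\Aut^*(X)$ on $\Nef^+(X)$ has a rational polyhedral fundamental domain.
\end{conjecture}

Kawamata \cite{Kaw97} and Totaro \cite{Tot} extended the conjecture to movable cones and to klt pairs. Gachet \cite{Gac} proves it for finite quotients of products of abelian varieties, symplectic varieties and rational surface pairs, and singles out the addition of Calabi--Yau factors as the next goal.

\subsection{Main results}

\begin{theorem}\label{thm-main}
Conjecture \ref{conj} holds for every unfibred Calabi--Yau manifold $X$. Moreover, every nonzero class in $\Nef^+(X)$ is big.
\end{theorem}

In particular $X$ has finitely many contractions up to automorphisms, and $\Aut(X)$ is finitely presented \cite[Corollary 4.15]{Loo}. We also obtain the following extension of Gachet's theorem for nef cones.

\begin{corollary}\label{cor-quot}
Let $(T,\Delta)$ be a product of an abelian variety, primitive symplectic varieties and rational surface pairs as in \cite[Theorem 1.4]{Gac}. Let $X_1,\dots,X_s$ be unfibred Calabi--Yau manifolds. Then the nef cone conjecture holds for every quotient of $(T,\Delta)\times\prod X_j$ by a finite group of automorphisms.
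\end{corollary}

Theorem \ref{thm-main} is reduced to a statement in which no automorphism appears. Call a nef class $\om$ \emph{normalized} if $\om^n=1$.

\begin{definition}
A sequence $(\om_i)$ of normalized ample classes on $X$ is \emph{anchored} if, along a subsequence, there are big integral classes $H_i$ with $H_i\cdot\om_i^{n-1}$ bounded.
\end{definition}

\begin{theorem}\label{thm-anchor}
Let $X$ be an unfibred Calabi--Yau manifold, and let $\xi\ne0$ be a real nef class with $\xi^n=0$. There are ample classes $A_i\to0$ such that the normalizations of $\xi+A_i$ form an anchored sequence.
\end{theorem}

Here is the plan. Since $X$ is unfibred, normalized classes have Seshadri constants bounded below at a very general point (Section \ref{sec-sesh}). This yields modifications of $\Omega_X$ with controlled second Chern character (Section \ref{sec-mod}). If that character tends to zero along a sequence, then $X$ contracts to torus quotients, and these provide the $H_i$ (Section \ref{sec-flat}). In Section \ref{sec-rays} we find such a sequence near $\xi$ in all cases but one. In the remaining case $c_2(X)$ determines a rational quadratic form, and the $H_i$ come from the geometry of numbers.

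The main difficulty is that $\Omega_X$ may be very unstable along infinitely many exceptional divisors. This is why we modify $\Omega_X$, and Proposition \ref{prop-common} is designed to overcome it.

\subsection{Relationship with previous work}
The conjecture is known for surfaces \cite{Ste,Tot}, abelian varieties \cite{PS}, hyperk\"ahler manifolds \cite{AV} and the quotients of \cite{Gac}. Xu \cite{Xu} derives it for rationally connected Calabi--Yau pairs from the existence of good minimal models. For Calabi--Yau manifolds there are results on explicit families, on Picard number two \cite{Ogu,LP}, and on deformations of threefolds \cite{Lut}; see \cite{LOP} for a survey. The recent preprints \cite{BCY} address the boundedness of Calabi--Yau threefolds. Our argument is independent of them and works in every dimension.

Several ideas are borrowed. Passing from bounded polarizations to automorphisms goes back to Szendr\H{o}i \cite{Sze}, and we use the general form due to Birkar \cite{Bir} and Serebrennikov \cite{Ser}. The use of $c_2$ on the boundary of the nef cone goes back to Wilson \cite{Wil}. Fibrations arising from small Seshadri constants are due to Nakamaye \cite{Nak} and Hwang--Keum \cite{HK}. Our elementary modifications are Langton's \cite{Lgt}. The idea of forcing a jet determinant to vanish along the diagonal of a square, in Lemma \ref{lem-square}, comes from the proof of nonvanishing in \cite{OAI}. Lemma \ref{lem-dioph} is in the spirit of intrinsic approximation on quadrics \cite{FKMS}.

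\subsection{Limitations and future directions}
We do not prove the conjecture for fibred manifolds, and we prove nothing about the movable cone. In the fibred case, one would need to bound the polarizations of the fibres as the fibration varies.

We rely on the recent preprints \cite{FL,HQZ,Ser}, and on the existence of good minimal models for klt pairs with pseudoeffective log canonical class \cite{OAI,HL}. The latter is used only in Lemma \ref{lem-contract}, to contract divisors of Iitaka dimension zero.

\section{Preliminaries}

From now on $X$ is an unfibred Calabi--Yau manifold of dimension $n$. We write $\alpha\preceq\beta$ if $\beta-\alpha$ is pseudoeffective. A \emph{model} is a smooth projective variety with a birational morphism to $X$. An \emph{alteration} is one with a generically finite surjective morphism to $X$. We omit pullbacks from the notation, and divide intersection numbers and volumes on an alteration by its degree. When a normalized class $\om$ is understood, we put $\deg D=D\cdot\om^{n-1}$.

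We write $\PP(\cV)$ for the bundle of rank one quotients of $\cV$, and $\zeta$ for its tautological class. A twist $\cV\langle D\rangle$ is nef if $\zeta+D$ is nef.

We usually drop the index of a sequence and pass to subsequences freely. The letters $C$ and $c$ denote positive constants. They may change from line to line, but never depend on the index or on auxiliary parameters.

We use the following facts.
\begin{itemize}
\item (Siu's inequality) If $P$ is nef, then $P\preceq n(\deg P)\,\om$.
\item Semistability with respect to a movable curve class $\gamma$ is preserved by tensor products \cite{GKP}. The \emph{slopes} of a sheaf are its Harder--Narasimhan slopes. If $K_Y$ is pseudoeffective, the slopes of $\Omega_Y$ lie in $[0,K_Y\cdot\gamma]$. The same holds for orbifold cotangent sheaves of log smooth pairs \cite{CP}.
\item (Langer's bound \cite{Lan}) If $\om$ is ample and $\cG$ is torsion-free with slopes at most $\mu\ge0$, then $h^0(\cG)\le C\rk\cG\,(\mu+O_\om(1+\log\rk\cG))^n$.
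\end{itemize}

\subsection{Consequences of having no fibration}

\begin{lemma}\label{lem-contract}
There is $\theta>0$ with the following property. Let $\om$ be a normalized class on a model $Y$, and let $R$ be a reduced divisor with $\deg(K_Y+R)<\theta$. Then there is a birational contraction $Y\dashrightarrow X_0$ to a $\Q$-factorial canonical variety with $K_{X_0}\equiv0$, which contracts exactly the components of $R$ and the divisors exceptional over $X$.
\end{lemma}

\begin{proof}
On a log resolution, let $\Delta$ be the reduced sum of the strict transform of $R$ and of all divisors exceptional over $X$. Then $K+\Delta$ is $\Q$-linearly equivalent to an effective divisor with support $\Delta$, and has degree less than $2\theta$. Its volume is at most $(2\theta)^n$, so it is not big for small $\theta$ by \cite{HMX}. The fibres of its Iitaka fibration have Kodaira dimension zero. As $X$ is unfibred, $\kappa(K+\Delta)=0$. Thus the image $R_X$ of $R$ in $X$ has Iitaka dimension zero. Take for $X_0$ a good minimal model of $(X,\delta R_X)$ with $\delta$ small.
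\end{proof}

\begin{lemma}\label{lem-fol}
Let $\om$ be a normalized class on a model $Y$. Let $\cG\subset T_Y$ be the foliation of a rational fibration with general fibre $F$ of dimension $0<d<n$. Then $-\deg c_1(\cG)\ge c\,(\om^d\cdot F)^{-1/d}$.
\end{lemma}

\begin{proof}
We have $\kappa(F)\ge0$, and the relative Iitaka fibration shows that $F$ is of general type. Take a weakly semistable reduction $Y'\to W'$ with $Y'$ mapping to $Y$. Base change ramifies only along invariant divisors, so $\deg K_{Y'/W'}=-\deg c_1(\cG)$. Add to $K_{Y'/W'}$ an arbitrarily small ample class from $W'$. By Viehweg's weak positivity theorem, this sum dominates a nef class $P$ on a higher model with $P^d\cdot F\ge\frac12\vol(K_F)$. The last number is at least $c$ by \cite{HMX}. Now restrict $P\preceq n(\deg P)\om$ to $F$.
\end{proof}

\subsection{A criterion for the cone conjecture}

We recall Looijenga's criterion \cite[Proposition 4.1, Application 4.14]{Loo}. If the translates of a rational polyhedral cone $\Pi\subset\Nef^+$ cover the ample cone, then they cover $\Nef^+$, and there is a rational polyhedral fundamental domain.

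\begin{lemma}\label{lem-finite}
Let $(H_i)$ be big integral classes on $X$ of bounded volume. Along a subsequence, there are $\gamma_i\in\Bir(X)$ and an ample $\Q$-class $A$ with $\gamma_i^*A\preceq H_i$.
\end{lemma}

\begin{proof}
The ample model of $H_i$ is canonical with $K\equiv0$, and $H_i$ becomes an ample Weil divisor on it. By Birkar's boundedness theorem \cite{Bir}, a fixed multiple of this divisor is very ample. By \cite[Theorems A and B]{Ser}, in their versions for klt Calabi--Yau pairs, crepant birational varieties of this kind with very ample divisors of bounded degree form finitely many isomorphism classes, and each has finitely many such polarizations up to automorphisms. So along a subsequence the polarized ample models are all isomorphic. These isomorphisms give the $\gamma_i$.
\end{proof}

\begin{proposition}\label{prop-crit}
Theorem \ref{thm-anchor} implies Theorem \ref{thm-main}.
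\end{proposition}

\begin{proof}
Let $\ell$ be the degree with respect to a fixed very ample divisor, and put
$$\mathcal D=\{x\in\Nef(X)\mid \ell(gx)\ge\ell(x)\text{ for all }g\in\Aut^*(X)\}.$$
The forms $\ell\circ g$ are integral classes of curves, so $\ell$ attains a minimum on the orbit of each ample class. Hence the translates of the closed cone $\mathcal D$ cover the ample cone. The nef cone is locally rational polyhedral inside the big cone. If $\mathcal D\setminus\{0\}$ consists of big classes, then $\mathcal D$ lies in a cone spanned by finitely many rational nef and big classes, and Looijenga's criterion concludes.

Suppose instead that $0\ne\xi\in\mathcal D$ is not big. Take $\om_i$ and $H_i$ from Theorem \ref{thm-anchor}. The volumes of the $H_i$ are bounded, so Lemma \ref{lem-finite} applies. The movable class $\gamma_i^*A$ has bounded $\om_i$-degree. Siu's inequality on a resolution of $\gamma_i$ gives $cA\preceq\gamma_{i*}\om_i$. The classes $\gamma_{i*}\om_i$ are movable and have volume one, so this inequality also bounds their $A$-degree. They therefore stay in a compact subset of the big cone.

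Such a subset meets finitely many Mori chambers \cite{BCHM}. We may thus assume $\gamma_i=\gamma_1g_i$ with $g_i\in\Aut(X)$, and then $g_{i*}\om_i$ is bounded. Since $(\xi+A_i)^n\to0$, we get $g_{i*}\xi\to0$. This contradicts $\xi\in\mathcal D$.
\end{proof}

\section{Seshadri constants}\label{sec-sesh}

\subsection{Successive minima}
Let $L$ be a big $\Q$-class on a smooth projective variety $Z$ of dimension $N$, and let $x$ be very general. Let $\mathrm{Bs}_t(x)$ be the intersection of the effective $\Q$-divisors in the class $L$ with multiplicity greater than $t$ at $x$. Ambro and Ito \cite{AI} define
$$\eps_j=\inf\{t\mid\operatorname{codim}_x\mathrm{Bs}_t(x)<j\}.$$
Then $w(L):=\eps_1$ is the supremum of the multiplicities at $x$, and $\eps(L):=\eps_N$ is the moving Seshadri constant. We need three facts.
\begin{enumerate}
\item[(a)] $\prod\eps_j\le\vol(L)\le N!\prod\eps_j$ \cite{AI}.
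\item[(b)] A divisor in the class $L$ with multiplicity $t'>t$ at $x$ has multiplicity at least $t'-t$ along each component of $\mathrm{Bs}_t(x)$ through $x$ \cite{EKL,AI}.
\item[(c)] For $m$ large and divisible, the image of $H^0(mL)$ in the $mt$-jets at $x$ has dimension at least $cm^N\prod\min(t,\eps_j)$.
\end{enumerate}
For (c), the convex body of leading exponents at $x$ in generic coordinates contains the coordinate simplex, and lies in the box, whose sides are the infinitesimal successive minima \cite{FL}. These are at most the $\eps_j$, hence comparable to them by (a).

\begin{proposition}\label{prop-thin}
Consider a sequence of pairs $(Z,L)$ of fixed dimension $N$. Put $s=\eps(L)$, and assume $w(L)/s\to\infty$. Then $Z$ has a rational fibration, with foliation $\cF$ and general fibre $F$ of dimension $0<d<N$, which is invariant under the automorphisms preserving $L$ and has the following properties.
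\begin{enumerate}
\item Every nef class $P\preceq L$ on a blow-up of $Z$ satisfies $P^d\cdot F\le Cs^d$.
\item If the slopes of $\Omega_Z$ for a movable class $\gamma$ lie in $[-\mu,\mu]$, then
$$-c_1(\cF)\cdot\gamma\le o(1)\,L\cdot\gamma/s+C\mu,$$
where $o(1)$ does not depend on $\gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $p=N-d$ with $\eps_{p+1}\le Cs$ and $\eps_p/s\to\infty$. Put $t=2\eps_{p+1}$. Both $\mathrm{Bs}_t(x)$ and $\mathrm{Bs}_{3t}(x)$ have dimension $d$ at $x$. Let $F$ be a common component of dimension $d$ through $x$. By (b), $\mathrm{Bs}_t(y)\subset\mathrm{Bs}_{3t}(x)$ for $y\in F$. So $\mathrm{Bs}_t(y)$ equals $F$ near a very general $y\in F$, and the varieties $F$ are the fibres of a rational fibration. It is canonical, hence invariant.

There are $p$ divisors in the class $L$ that meet properly at $x$ and have multiplicities at least $\eps_j/2$ there, for $j\le p$. By (b) they have multiplicities at least $\eps_j/4$ along $F$. Let $P'$ be the mobile part of a linear system containing them. Intersecting their mobile parts successively gives
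$$(P^d\cdot F)\prod_{j\le p}\eps_j/4\le P^dP'^p\le\vol(2L).$$
With (a), this proves (1).

For (2), put $k=m\eps_p$, and let $\cQ$ be the subsheaf of the jet bundle $J^k(mL)$ generated by global sections. Then $c_1(\cQ)\cdot\gamma\ge0$, and $\rk\cQ\ge ck^p(ms)^d$ by (c). Let $\mathcal C\subset\Omega_Z$ be the conormal sheaf of $\cF$. By (b), the graded sheaf of $\cQ$ lies in $\mathcal A\otimes\cO(mL)$, where $\mathcal A\subset\bigoplus_{j\le k}\Sym^j\Omega_Z$ is the saturated subsheaf spanned by the monomials with at most $mt$ factors outside $\mathcal C$. Hence $\rk\cQ\ge c\rk\mathcal A$.

Put $\lambda=-c_1(\mathcal C)\cdot\gamma$, which we may assume positive. The slopes of $\mathcal C$ are at most $\mu$, and one of them is at most $-\lambda/N$. Those of $\Omega_Z/\mathcal C$ are at most $\lambda+C\mu$. The slopes of $\mathcal A$ are the corresponding sums, indexed by monomials. In any fixed positive proportion of these monomials, the smallest slope of $\mathcal C$ occurs at least $ck$ times on average. Therefore
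$$0\le mL\cdot\gamma+Ck\mu+mt\lambda-ck\lambda.$$
As $mt=o(k)$, we get $\lambda\le CL\cdot\gamma/\eps_p+C\mu$, which gives (2).
\end{proof}

\begin{corollary}\label{cor-thick}
Every normalized ample class $\om$ on $X$ satisfies $\eps(\om)\ge c$.
\end{corollary}

\begin{proof}
Otherwise Proposition \ref{prop-thin} applies with $\gamma=\om^{n-1}$ and $\mu=0$. It gives $\om^d\cdot F\le Cs^d$ and $-\deg c_1(\cF)=o(1/s)$, against Lemma \ref{lem-fol}.
\end{proof}

If $\om$ is normalized on a model and $\eps(\om)\ge c$, then intersecting with $(\om-cE_x)^{n-1}$ on the blow-up of $x$ gives
\begin{equation}\label{eq-width}
w(L)\le C\deg L.
\end{equation}

\subsection{Nef subsheaves of the cotangent bundle}
We write $\Omega$ for the pullback of $\Omega_X$ to an alteration. Let $\cN\subset\Omega$ be a locally free subsheaf of rank $n$, with determinant divisor $B$. Put $\cN^+=\cN(B)$. It contains $\Omega$, and its dual is $\bigwedge^{n-1}\cN\otimes K_X^{-1}$. If $\cN\langle D\rangle$ is nef, then so are $nD-B$ and $(\cN^+)^*\langle(n-1)D\rangle$.

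\begin{lemma}\label{lem-nef}
For every normalized ample class $\om$ on $X$, there is such a subsheaf $\cN$ on some alteration with $\cN\langle C\om\rangle$ nef.
\end{lemma}

\begin{proof}
By Corollary \ref{cor-thick} there is a $\Q$-class $L$, with $C\om-L$ ample, such that $mL$ separates $m$-jets on a dense open set $U$ for some large $m$. A point of $\PP(\Omega_X)$ over $x$ is a hyperplane in $\mathfrak m_x/\mathfrak m_x^2$. Give weight $2$ to local coordinates in this hyperplane and weight $1$ to the remaining one. The resulting filtration does not depend on the coordinates. Dividing by the functions of weight greater than $m$ defines a quotient bundle of $J^m(mL)$ on $\PP(\Omega_X)$, generated by global sections over $U$. The average exponents of a monomial of weight at most $m$ are asymptotically $m/(n+1)$ and $m/(2n+2)$. So the determinant of this bundle is numerically proportional to $L+a\zeta$, with $a\to1/(2n+2)$.

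After a finite cover of $X$, we thus have a line bundle $\Lambda$ with $C\om-\Lambda$ ample, such that a multiple of $(n+1)\zeta+\Lambda$ is free over a dense open set. Let $W$ be a resolution of the cyclic cover of $\PP(\Omega)$ along a general member. The direct image of the relative canonical sheaf of $W$ has a direct summand which is a subsheaf of full rank of $\Omega\otimes K_X\otimes\Lambda$. This remains true if we first make a further alteration. Choose one with normal crossing discriminant and unipotent monodromy. Then the direct image is locally free and nef \cite{Kaw81}.
\end{proof}

\begin{corollary}\label{cor-prime}
For $\om$ as above, every prime divisor $E\subset X$ satisfies $E\preceq C(1+\deg E)\om$.
\end{corollary}

\begin{proof}
Put $\mathcal T=(\cN^+)^*\subset\Omega^*$, and let $z$ be a local equation of $E$. Let $b$ be the minimum of $\operatorname{ord}_{E'}v(z)/\operatorname{ord}_{E'}z$, over the divisors $E'$ dominating $E$ and the local sections $v$ of $\mathcal T$. If $b\ge1/2$, pushing forward the determinant divisor of $\mathcal T$ gives $E\preceq C\om$.

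Otherwise take $E'$ realizing $b$. The rule $v\mapsto v(z)z^{-b}$ defines a nonzero map from $\mathcal T|_{E'}$ to the $\Q$-line bundle $(1-b)E|_{E'}$. It has no poles, by the negativity lemma, because $\mathcal T$ is nef over $X$. So $(E+C\om)|_E$ is pseudoeffective. Restricting sections successively to $E$ now gives
$$\vol(\sigma\om-E)\ge\sigma^n-n(\sigma+C)^{n-1}\deg E,$$
which is positive for $\sigma=C'(1+\deg E)$.
\end{proof}

\section{Modifications of the cotangent bundle}\label{sec-mod}

\subsection{Basic inequalities}
A \emph{modification} is a reflexive sheaf $\cE$ on an alteration, identified with $\Omega$ at the generic point. Sums of modifications are replaced by their reflexive hulls. Let $B(\cE,\cE')$ be the divisor of the torsion sheaf $(\cE+\cE')/(\cE\cap\cE')$, and put
$$B(\cE)=B(\cE,\Omega),\qquad e(\cE)=-\ch_2(\cE).$$
Thus $e(\Omega)=c_2(X)$. The letter $S$ denotes a product of $n-2$ nef classes. Reflexive hulls increase $\ch_2\cdot S$, so
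\begin{equation}\label{eq-submod}
e(\cE+\cE')S+e(\cE\cap\cE')S\le e(\cE)S+e(\cE')S.
\end{equation}
Let $D$ be nef, and suppose that the slopes of $\cE$ for $DS$ have absolute value at most $\lambda D^2S$. Bogomolov's inequality and the Hodge index theorem, applied to the Harder--Narasimhan factors, give
\begin{equation}\label{eq-bog}
e(\cE)S\ge-C\lambda^2D^2S.
\end{equation}
If some $\cN\langle D\rangle$ is nef and $B(\cE)\preceq CD$, the hypothesis holds with $\lambda=C$ for every $S$. Here and below, statements for nef classes follow from those for nearby rational ample classes.

\begin{lemma}\label{lem-barrier}
Let $\om$ be normalized and ample on $X$. Let $D$ be a nef class on an alteration, with $\om\preceq D$ and $B(\cE)\preceq D$. On a further alteration there is $\cN\subset\Omega$ with $\cN\subset\cE\subset\cN^+$ and $\cN\langle CD\rangle$ nef.
\end{lemma}

\begin{proof}
Take $\cN_0$ with $\cN_0\langle C_0\om\rangle$ nef. Resolving a linear system in the big class $CD-C_0\om-B(\cE)$, and passing to a cover, we find an integral divisor $G\ge B(\cE)$ with $CD-C_0\om-G$ nef. Put $\cN=\cN_0(-G)$.
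\end{proof}

\begin{lemma}\label{lem-chain}
Let $\cN_j\subset\Omega$ and nef classes $D_j$ be given for $0\le j\le l$, with $\cN_j\langle D_j\rangle$ nef and $D_{j-1}\preceq2D_j$. Then $\cH=\sum\cN_j$ satisfies $e(\cH)S\le C\sum D_j^2S$, and $B(\cH)\preceq nD_j$ for all $j$.
\end{lemma}

\begin{proof}
The Chern class inequalities for nef bundles give $e(\cN_j)S\le CD_j^2S$. The intersection $\cE$ of $\cN_j$ with the sum of the earlier terms contains $\cN_j\cap\cN_{j-1}$. So $B(\cE)\preceq3nD_j$, and $e(\cE)S\ge-CD_j^2S$ by \eqref{eq-bog}. Apply \eqref{eq-submod} inductively.
\end{proof}

\begin{lemma}\label{lem-compare}
Let $\cE'\subset\cE$ be reflexive sheaves of the same rank. Suppose that the divisor $B=\sum b_EE$ of $\cE/\cE'$ satisfies $B\preceq D$ with $D$ nef. Let $m_E\ge0$ be such that the $S$-slopes of $\cE|_E$ are at least $-m_E$. Then
$$e(\cE)S\le e(\cE')S+\sum b_Em_E+BDS.$$
\end{lemma}

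\begin{proof}
By continuity and the Mehta--Ramanathan theorem, we may work on a general complete intersection surface, with $D$ rational. The Zariski decomposition of $D-B$ gives $G\ge B$ with $D-G$ nef. Blow up to make $G$ a normal crossing divisor; the exceptional curves have $m_E=0$. Then take a Kawamata cover ramified to a large divisible order $N$ along $G$.

Filter $\cE/\cE'$ by the images of $\cE(-\lfloor sG\rfloor)$ for $0\le s\le1$, raising one coefficient at a time. A graded piece of rank $q$ on $E$ is a quotient of $\cE(-G')|_E$, where $G'-sG$ has coefficients in $[-1,0]$. Its $\ch_2$ is at least $-q(m_E+G'E+E^2/2)$. We have $sGE\le DE$, and the ranks $q$ along $E$ add up to $b_E$. The terms coming from $G'-sG$ and $E^2$ contribute $O(1/N)$ in total. Let $N\to\infty$.
\end{proof}

For an ample class $\om$ on an alteration and $\tau>0$, put
$$\Phi_\tau(\cE)=e(\cE)\om^{n-2}+2\tau\deg B(\cE).$$

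\begin{lemma}\label{lem-langton}
Suppose that $\cN\langle\tau\om\rangle$ and $(\cN^+)^*\langle\tau\om\rangle$ are nef, and that $B(\cN)$ has normal crossings. Pass to a sufficiently ramified Kawamata cover along $B(\cN)$. Let $\cE$ minimize $\Phi_\tau$ among the modifications with $\cN\subset\cE\subset\cN^+$. Then for each component $E$ of $B(\cN)$, the slopes of $\cE|_E$ have absolute value at most $3\tau\deg E$.
\end{lemma}

A minimizer exists for rational $\om$ and $\tau$, since $\Phi_\tau$ is then discrete, and bounded below by \eqref{eq-bog}.

\begin{proof}
On the cover we may assume $|E^2\om^{n-2}|\le\tau\deg E$. Suppose that $\cE|_E$ has a semistable quotient $\cQ$ of rank $q$ and slope less than $-3\tau\deg E$. The map $\cN\to\cQ$ vanishes, so the kernel of $\cE\to\cQ$ is a competitor. Passing to it changes $\Phi_\tau$ by at most
$$c_1(\cQ)\om^{n-2}-\tfrac q2E^2\om^{n-2}+2\tau q\deg E<0.$$
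This is impossible. The same argument for $\cE^*$ gives the upper bound.
\end{proof}

\subsection{From Chern numbers to sections}

\begin{lemma}\label{lem-sections}
Let $\om$ be a normalized ample class on an alteration $Y$, and let $0<\eta\le1$. Let $\cE$ be a $\Q$-line bundle or a reflexive sheaf of rank $n$, with slopes in $[-\eta,\eta]$ and $e(\cE)\om^{n-2}\le\eta$. Suppose that $\cE^*\langle\sigma\om\rangle$ is nef on very general complete intersection surfaces of large multiples of $\om$. Then on $\PP(\cE)$,
$$\vol(\zeta+\tau\om)\ge c\tau^n-C_\sigma\eta\qquad(0<\tau\le1).$$
\end{lemma}

\begin{proof}
We may assume that $H=a\om$ is very ample with $a$ large. Cut $Y=Y_n\supset\dots\supset Y_1$ by very general members of $|H|$. Let $\cG$ be the $k$-th reflexive symmetric power of $\cE$, and put $h^i_d(j)=h^i(Y_d,\cG(jH))/\rk\cG$. We neglect terms of lower order in $k$, and divide by the degree of $Y$.

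Restriction to $Y_1$ preserves slopes. Summing sections over this curve gives $h_2^0(j)\le\frac12H^n(j+k\eta/a)_+^2$. By duality, $h_2^2(j)\le\frac12H^n(-j+k\eta/a)_+^2$. Bogomolov's inequality and the Hodge index theorem give $|c_1(\cE)^2\om^{n-2}|\le C\eta$. So Riemann--Roch yields, for $|j|\le(\sigma+1)k/a$,
$$h_2^1(j)\le C_\sigma\eta H^n(k/a)^2,\qquad h^0_2(j)\ge\tfrac12H^nj_+^2-C_\sigma\eta H^n(k/a)^2.$$
For $j\le-(\sigma+1)k/a$ we have $h^1_2(j)=0$, by duality and Fujita vanishing.

Write $\Sigma u(j)=\sum_{j'\le j}u(j')$. Since $\cG$ is reflexive, $h^1_d(j)=0$ for $j\ll0$. The restriction sequences then give
$$h^1_d\le\Sigma h^1_{d-1},\qquad h^0_d\ge\Sigma(h^0_{d-1}-h^1_{d-1}).$$
For the second inequality, note that the kernels of the successive maps $H^1(\cG((j'-1)H))\to H^1(\cG(j'H))$ have total dimension at most that of their cokernels. Hence $h^0_n\ge\Sigma^{n-2}(h^0_2-(n-2)h^1_2)$. At $j=\tau k/a$ this is at least $k^n(\tau^n/n!-C_\sigma\eta)$.
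\end{proof}

The \emph{Hodge norm} of a normalized ample class is given by $\|\alpha\|^2=2(\deg\alpha)^2-\alpha^2\om^{n-2}$.

\begin{corollary}\label{cor-hodge}
Let $\om$ be normalized and ample on $X$. For every $\alpha\in N^1(X)$ there is an effective $\R$-divisor $D$ with $\pm\alpha\preceq D$ and $\deg D\le C\|\alpha\|$.
\end{corollary}

\begin{proof}
We may assume that $\alpha$ and the ray of $\om$ are rational. Put $\eta=\|\alpha\|$ and $\alpha_0=\alpha$. Choose $K_0\gg\eta$ with $K_0\om-\alpha$ big, and put $K_j=2^{-j}K_0$. As long as $K_j\ge C_1\eta$, for a large constant $C_1$, we construct $\alpha_j$ with
$$K_j\om-\alpha_j\text{ big},\qquad|\deg\alpha_j|\le2\eta,\qquad\alpha_j^2\om^{n-2}\ge-\eta^2.$$

Restrict an effective divisor in the class $K_j\om-\alpha_j$ to a general complete intersection surface. Its components stay irreducible, so the negative part of its Zariski decomposition is the restriction of an effective divisor $N_j$ on $X$. Orthogonality gives
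$$(\alpha_j+N_j)^2\om^{n-2}\ge\alpha_j^2\om^{n-2}+2K_j\deg N_j.$$
The left side is at most $(2\eta+\deg N_j)^2$, and $\deg N_j\le K_j+2\eta$. Hence $\deg N_j\le C\eta^2/K_j$, and these degrees add up to at most $\eta$. Lemma \ref{lem-sections}, applied to $(\alpha_j+N_j)/K_j$ with $\sigma=1$, shows that $\alpha_j+N_j+K_{j+1}\om$ is big. So we may put $\alpha_{j+1}=-\alpha_j-N_j$.

The last two steps show that $D=\sum N_j+C\eta\,\om$ works for both signs.
\end{proof}

\section{Almost flat sequences}\label{sec-flat}

\begin{definition}\label{def-flat}
A sequence $\om^X$ of normalized ample classes on $X$ is \emph{almost flat} if there are a model $\pi\colon Y\to X$, normalized classes $\om$ on $Y$ with $\om^X\preceq C\om$ and $\pi_*\om\preceq C\om^X$, and modifications $\cE$, such that
$$B(\cE)\preceq C\om,\qquad \deg(K_Y+B(\cE))\to0,\qquad e(\cE)\om^{n-2}\le o(1).$$
Degrees are taken with respect to $\om$.
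\end{definition}

\begin{theorem}\label{thm-flat}
An almost flat sequence is anchored.
\end{theorem}

We first prove an analogue for line bundles. In this section $\om$ is a sequence of normalized classes on a model $Y$, with $\eps(\om)\ge c$ and $\deg K_Y\to0$. After a perturbation, they are multiples of rational ample classes. A sequence of classes $N$ is \emph{negligible} if $\pm N\preceq D$ with $\deg D\to0$.

\begin{proposition}\label{prop-line}
If $N$ is a negligible sequence of line bundles, there are reduced divisors $R$ with $\deg R\to0$ such that $N$ is torsion on $Y\setminus R$.
\end{proposition}

\subsection{Two projective bundles}\label{subsec-bundles}
Let $\cV$ be either a negligible sequence of line bundles, or $\Omega_Y$ in the situation of Definition \ref{def-flat}. Put $r=\rk\cV$.

\begin{lemma}\label{lem-D}
There are effective classes $D\succeq K_Y$ with $\deg D\to0$ such that the slopes of $\cV$ for any movable class $\gamma$ have absolute value at most $D\cdot\gamma$, and such that on $\PP(\cV)$,
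$$\vol(\zeta+D+\tau\om)\ge c\tau^n-o(1)\qquad(0<\tau\le1).$$
\end{lemma}

\begin{proof}
Only the volume bound for $\Omega_Y$ needs proof. Take $\cN\subset\cE\subset\cN^+$ from Lemma \ref{lem-barrier}, with twist $C\om$. Perturb $\om$ to an ample class on the alteration. Let $\cE_1$ be a minimizer as in Lemma \ref{lem-langton}, for a large constant $\tau_0$. We have $\deg B(\cE_1)\le C$, and \eqref{eq-bog} gives
$$e(\cE_1)\om^{n-2}\ge-C(\deg K_Y+\deg B(\cE_1))^2.$$
Since $\Phi_{\tau_0}(\cE_1)\le\Phi_{\tau_0}(\cE)\le o(1)$, both $\deg B(\cE_1)$ and $e(\cE_1)\om^{n-2}$ tend to zero.

The twist $\cE_1^*\langle3\tau_0\om\rangle$ is nef on complete intersection surfaces. For curves in $B(\cN)$ this is Lemma \ref{lem-langton}, and for the other curves it follows from $(\cN^+)^*\subset\cE_1^*$. So Lemma \ref{lem-sections} applies to $\cE_1\subset\Omega_Y(B(\cE_1))$. Let $D$ be $K_Y$ plus the pushforward of $B(\cE_1)$ to $Y$, divided by the degree. Averaging $B(\cE_1)$ over a Galois closure does not decrease the volume, by log-concavity. The bound follows.
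\end{proof}

Let $M\to\infty$ so slowly that $M^3\deg D\to0$ and the error term in Lemma \ref{lem-D} is $o(M^{-2n})$. Put $\bar\om=\om+M^3D$. Consider
$$Z_1=\PP(\cV)\to Y,\qquad Z_2=\PP(p_1^*\cV\oplus p_2^*\cV)\to Y\times Y,$$
with the classes $L_j=M\zeta+\bar\om$. On $Y\times Y$, a class from $Y$ stands for the sum of its two pullbacks. Note that $\zeta+\bar\om/M^2$ is big. Lemma \ref{lem-D} gives lower bounds for the volumes, using the decomposition of the symmetric powers of a direct sum for $Z_2$. Langer's bound gives upper bounds. We obtain
\begin{equation}\label{eq-vols}
\vol(L_j)\asymp\vol(L_j-\om/2)\asymp M^{jr-1}.
\end{equation}

By Langer's bound again, the sections of $m(L_j-\om/2)$ generate a subsheaf of rank at least $c(mM)^{jr-1}$ in the direct image. On a general fibre of positive dimension, the mobile part $P$ of $L_j-\om/2$ therefore has volume at least $cM^{jr-1}$, and multiplicities at most $M$. Hence
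\begin{equation}\label{eq-fibre}
P\text{ has Seshadri constant at least }cM\text{ on the general fibre.}
\end{equation}
From \eqref{eq-vols} and \eqref{eq-fibre} we get $c\le\eps(L_j)=o(M)$.

\begin{lemma}\label{lem-square}
If $w(L_1)=o(M)$, then $\eps(L_2)\le Cw(L_1)$.
\end{lemma}

\begin{proof}
Put $w=w(L_1)$. Suppose that $mL_2$ separates $k$-jets at a general point, where $k=Kmw$ with $K$ a large constant and $m$ large. Let $J\asymp k^{2n+2r-1}$ be the rank of the jet bundle. Choose $J$ sections that generate it generically. Their determinant $\mathsf W$ is a nonzero section of
$$J\Bigl(mL_2+\frac{k}{2n+2r}K_{Z_2}\Bigr).$$

For $\lambda\in\CC^*$, the points $[v:\lambda v]$ over the diagonal form a copy of $Z_1$ in $Z_2$. Its conormal bundle has graded pieces $\Omega_Y$ and $\cV(-\zeta)$. At a point $z$ of this copy, the image of $H^0(mL_2)$ in the $2k$-jets has dimension at most
$$\sum_{a+b\le2k}h^0\bigl(Y,\Sym^a\Omega_Y\otimes\Sym^b\cV\otimes\Sym^{mM-b}\cV\otimes\cO(2m\bar\om)\bigr).$$
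These bundles have slopes at most $Cm$. By Langer's bound the sum is at most $Ck^{n+r}(mM)^{r-1}m^n$. As $w^{n+r-1}\ge cM^{r-1}$, this is at most $J/2$ for $K$ large. After a change of basis, half of our sections vanish to order $2k$ at $z$. So $\mathsf W$ vanishes to order at least $Jk/2$ at $z$.

The union of these copies is invariant under scaling of the two summands. A nonzero bihomogeneous component of $\mathsf W$ is thus a section on $Z_1\times Z_1$ that vanishes to order $Jk/2$ along the diagonal. Restrict it to $Z_1\times\{z\}$ with $z$ very general. Its class there is $\preceq CJmL_1$. Hence $k\le Cmw$ with $C$ independent of $K$, which bounds $K$.
\end{proof}

\begin{lemma}\label{lem-det}
Suppose that Proposition \ref{prop-thin} applies to $(Z_j,L_j)$. Let $\cF'$ be the vertical part of $\cF$, and put $\cF''=\cF/\cF'$. Then $\det\cF'$ and $\det\cF''$ have the form $a\zeta+N'$, where $a=o(M)$ and $N'$ is negligible on each factor $Y$.
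\end{lemma}

\begin{proof}
Suppose that $a\zeta+N'$ maps nontrivially to an exterior power of $\Omega_{Z_j}$, of the vertical tangent bundle, or of the tangent bundle of the base. Using the Euler sequence and pushing forward, we get $a\le C$ and $N'\preceq C(|a|+1)D$.

Let $\gamma_0$ be a movable class on the base, and put $x=\bar\om\cdot\gamma_0/M$. Let $\gamma$ be the class over $\gamma_0$ with $\zeta\cdot\gamma=x$. It is nonnegative on effective divisors, hence movable. As $D\cdot\gamma_0\le x/M^2$, all line bundles as above have $\gamma$-degree at most $Cx$. So the slopes of $\Omega_{Z_j}$ are $O(x)$, while $L_j\cdot\gamma=2Mx$.

Proposition \ref{prop-thin}(2) now shows that each of the two determinants satisfies $ax+N'\cdot\gamma_0\ge-o(Mx)$. Together with the upper bounds for $a$ and $N'$, this gives $a=o(M)$ and $|N'\cdot\gamma_0|\le o(1)\,\bar\om\cdot\gamma_0$, uniformly in $\gamma_0$.
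\end{proof}

\subsection{Line bundles}

\begin{proof}[Proof of Proposition \ref{prop-line}]
Take $\cV=N$. Then $w(L_1)\le C$ by \eqref{eq-width}, so $\eps(L_2)\le C$, whereas $\vol(L_2)\to\infty$. Proposition \ref{prop-thin} gives a foliation $\cF$ on $Z_2$ with leaves of bounded degree. It is invariant under $\CC^*$ and under the exchange of the factors. By \eqref{eq-fibre} it has no vertical part.

Remove the two natural sections of $Z_2$, divide by $\CC^*$, and restrict to $Y\times\{y\}$ with $y$ very general. Then $\cF$ gives a subsheaf $\bar\cF\subset\mathrm{At}(N)\oplus(T_y\otimes\cO_Y)$, where $\mathrm{At}(N)$ is the Atiyah bundle. By Lemma \ref{lem-det}, $\deg c_1(\bar\cF)\to0$. The sheaf $\cF_1=\bar\cF\cap\mathrm{At}(N)$ has degree at least $-o(1)$, and it injects into $T_Y$.

The image of $\cF_1$ is tangent to a fibration of $Y$. Its fibres come from the fibres of the projections of the leaves of $\cF$ to the second factor. They have bounded degree, because subvarieties through $y$ have degree at least $c$. By Lemma \ref{lem-fol}, $\cF_1$ has rank $0$ or $n$.

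If the rank is $n$, let $R$ be the support of the determinant divisor of $\cF_1\to T_Y$. Then $\deg R\to0$. Outside $R$, the sheaf $\cF_1$ is a flat connection on $N$ with algebraic leaves. Its monodromy is finite, so $N$ is torsion there.

If the rank is $0$, then by symmetry $\bar\cF$ injects both into $T_y\otimes\cO_Y$ and into $T_Y$. The first injection makes it trivial outside a divisor $R$ with $\deg R\to0$. The second then gives a nonzero vector field on the variety $X_0$ of Lemma \ref{lem-contract}. This is impossible, because $X_0$ is not uniruled and $H^1(\cO_{X_0})=0$.
\end{proof}

\subsection{The cotangent bundle}

\begin{proof}[Proof of Theorem \ref{thm-flat}]
Take $\cV=\Omega_Y$. If $w(L_j)/\eps(L_j)$ were bounded for both $j$, then \eqref{eq-vols} would give
$$w(L_1)\asymp M^{(n-1)/(2n-1)},\qquad\eps(L_2)\asymp M^{(2n-1)/(4n-1)}.$$
The second exponent is larger, against Lemma \ref{lem-square}. So Proposition \ref{prop-thin} gives a foliation $\cF$ on $Z_1$ or $Z_2$. It is not vertical, by \eqref{eq-fibre} and Proposition \ref{prop-thin}(1). By Lemma \ref{lem-det} and Proposition \ref{prop-line}, there is $R$ with $\deg R\to0$ outside which $\det\cF'$ and $\det\cF''$ are multiples of $\zeta$ up to torsion. Let $X_0$ be given by Lemma \ref{lem-contract}.

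\smallskip
\emph{Step 1: $X_0$ is a quasi-\'etale quotient of an abelian variety.}
Suppose not. By \cite{GGK,Dru,HP}, a quasi-\'etale cover of $X_0$ is the product of an abelian variety and of factors $X_j$, whose complexified holonomy groups $G_j$ are special linear or symplectic. The flat factor, and each monodromy orbit of the other factors, defines a fibration of $X_0$ with fibres of Kodaira dimension zero. So there is no flat factor, and the monodromy permutes the $X_j$ transitively. In the case of $Z_2$, let $j$ run over the factors of both copies of $X_0$. The symmetries of $\cF$ then still permute the indices transitively.

The Pl\"ucker sections of $\cF'$ and $\cF''$ are holomorphic tensors on the smooth locus, up to torsion. They are parallel by the Bochner principle \cite[Theorem A]{GGK}. So $\cF'$ and $\cF''$ are invariant under $\prod G_j$. Write a point of the projective bundle as a tangent vector $z=(z_j)\in\bigoplus V_j$, and work on the open orbit, where all $z_j\ne0$. The Pl\"ucker section of $\cF''$ does not vanish there. Hence $\cF''$ is a subbundle outside codimension two.

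The foliation $\cF'$ corresponds to a subalgebra $\mathfrak k\subset\bigoplus\mathfrak g_j$ containing the stabilizer of $[z]$. The stabilizer of $[z_j]$ is a maximal subalgebra of $\mathfrak g_j$. If $\mathfrak k$ surjects onto $\mathfrak g_j$, then $\mathfrak k\cap\mathfrak g_j$ is a nonzero ideal, so $\mathfrak g_j\subset\mathfrak k$. By transitivity there are two cases.

In the first case $\cF'$ is the whole vertical bundle. Then $\cF$ comes from the base, and $\cF''$ is a nonzero sum of some $V_j$. By transitivity it is the sum of all of them. So $\cF$ is the whole tangent bundle, which is false.

In the second case every $[z_j]$ is constant along $\cF'$. The space $\cF''_z\ne0$ contains a vector fixed by the unipotent radical of the stabilizer of $z$. Such a vector has the form $u(z)=\sum c_jz_j$. By invariance, $u(z)\in\cF''_z$ for all $z$, with the same constants. Pick $j$ with $c_j\ne0$. Lift $u(z)$ to $\cF$ and project to the tangent space of $\PP(\Omega_{X_j})$. The result does not depend on the lift. Fix general values of the other variables, and take the part of degree one in $z_j$. We get a lifting of $\cO(-1)\subset T_{X_j}$ to the tangent bundle of $\PP(\Omega_{X_j})$. It is regular in codimension one, hence over the whole smooth locus of $X_j$.

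Such a lifting is a holomorphic projective connection. As $K_{X_j}$ is trivial, the smooth locus has a holomorphic affine connection, which extends to the orbifold charts in codimension two. So the orbifold second Chern class of $X_j$ vanishes on complete intersection surfaces. By \cite{LT}, $X_j$ is a quasi-\'etale quotient of an abelian variety. This contradicts $G_j\neq1$.

\smallskip
\emph{Step 2: a polarization on $X_0$.}
Write $X_0=\mathbf A/G$, where $G$ contains no translation. As $H^2(\cO_{X_0})=0$, we have $N^1(X_0)=H^2(\mathbf A,\R)^G$. The ample cone is a connected component of the set of nondegenerate forms in this space. The group $\mathrm{GL}_{2n}(\Z)$ has finitely many conjugacy classes of finite subgroups. So $|G|$ is bounded, and there are finitely many possibilities for the lattice $H^2(\mathbf A,\Z)^G$ with its ample cone and top intersection form.

For each possibility that occurs, \cite[Theorem 1.4]{Gac} gives a rational polyhedral fundamental domain. A rational nef class on $X_0$ is semiample, hence zero or ample, as $X$ is unfibred. So the normalized ample classes form a compact set modulo the automorphisms of these data. The pushforward $\om_0$ of $\om$ to $X_0$ is ample of volume at least one. Hence there is an ample Cartier divisor $H$ on $X_0$ with $H\preceq C\om_0$.

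\smallskip
\emph{Step 3: its degree.}
On a common resolution write $\om_0=\om+\sum s_EE$, and put $x=\deg\om_0$. By \eqref{eq-width}, $w(\om_0)\le Cx$. Using translations and norms, we see that an effective divisor in the class $\om_0$ has multiplicity at most $Cx$ at every point of $\mathbf A$. Its log canonical threshold on $X_0$ is thus at least $c/x$. So $s_E\le Cx\,a(E)$, where $a(E)$ is the log discrepancy over $X_0$.

Only the divisors of $Y$ have nonzero degree, and for them $\sum a(E)E\le2K_Y+R$. Therefore $x\le1+o(1)x$, and $\deg H\le C$. Siu's inequality gives $H\preceq C\om$. The pushforward of $H$ to $X$ is big, integral and $\preceq C\om^X$.
\end{proof}

\section{Nef classes of volume zero}\label{sec-rays}

We now prove Theorem \ref{thm-anchor}. Fix $\xi$ and an ample class $A$; constants may depend on both. Let $\nu$ be the numerical dimension of $\xi$, and put $m=n-\nu$. The classes
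$$\om_t=t^{-m/n}(\xi+tA)$$
have volume tending to a positive constant as $t\to0$, and we treat them as normalized.

\subsection{Numerical dimension less than $n/2$}

\begin{lemma}\label{lem-top}
Let $\cV$ be a fixed locally free modification with $B(\cV)\preceq C\om_t$ for all small $t$. If $S$ is a fixed product of nef classes containing the factor $\xi^\nu$, then $e(\cV)S\le0$. In particular $c_2(X)S=0$.
\end{lemma}

\begin{proof}
Take $\cN\subset\cV$ from Lemma \ref{lem-barrier}, with twist $C\om_t$. Choose an ample class $A_1$ with $\cV\langle A_1\rangle$ nef. Lemmas \ref{lem-chain} and \ref{lem-compare} give $e(\cV)S\le C\om_t(\om_t+A_1)S$. As $\xi S=0$, this is $O(t^{1-m/n})$. The last claim follows from Miyaoka's inequality \cite{Miy}.
\end{proof}

If $\nu<n/2$, we obtain $c_2(X)\om_t^{n-2}=O(t^{2m/n-1})\to0$. So $(\om_t)$ is almost flat, hence anchored.

\subsection{Numerical dimension greater than $n/2$}
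A prime divisor $E$ with $E\xi^\nu A^{m-1}=0$ has $\om_t$-degree tending to zero. By Lemma \ref{lem-contract}, any finite set of such divisors can be contracted, so they are numerically independent. Let $R$ be their sum.

\begin{lemma}\label{lem-mmp}
There is a projective $\Q$-factorial dlt pair $(Y',R')$ containing $X\setminus R$ as an open set, with $R'$ the divisorial part of the complement, such that the following hold.
\begin{enumerate}
\item The class $\xi$ descends to a nef class on $Y'$.
\item For each component $E$ of $R'$ and each ample $\Q$-class $H$, the class $(K_{Y'}+R'+H+M\xi)|_E$ is pseudoeffective for $M\gg0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y_0$ be a log resolution of $R$, with reduced total transform $R_0$. Let $G_j$ be general ample $\Q$-divisors spanning $N^1(Y_0)$, and put $A_0=\sum G_j$. For small rational $\delta>0$ choose a klt boundary $\Delta\sim_\Q R_0+\delta A_0$ with $\Delta\ge\delta A_0/2$. Run the $(K+\Delta+M\xi)$-MMP with scaling of $A_0$, which terminates \cite{BCHM}.

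We claim that all steps are $\xi$-trivial for $M\gg0$. Suppose that this holds up to some step. Then $\xi$ is still nef, and all steps so far, including the next one, are $(K+\Delta)$-negative. Let $\Gamma$ be a curve of minimal degree in the next ray. The bound on lengths of extremal rays for $\Delta-\delta G_j/2$ gives $G_j\Gamma\le4n/\delta$. Since $A_0\Gamma>0$, all $G_j\Gamma$ are bounded. Cartier indices are uniformly bounded along any MMP of a fixed klt pair with big boundary \cite[Theorem 1.1]{HQZ}. So $\xi\Gamma$ lies in a finite set that does not depend on $M$. As $M\xi\Gamma\le2n$, the claim follows.

The steps are $(K+R_0)$-negative, so they preserve the dlt property and do not touch $X\setminus R$. The contracted divisors are the components of the divisorial negative part of $K+R_0+\delta A_0+M\xi$. They form a subset of the components of $R_0$ which grows as $\delta$ decreases. Let $Y'$ be the output for a $\delta$ at which this subset has stabilized. A surviving component is not in the negative part for any smaller $\delta$, which gives (2).
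\end{proof}

In codimension two, $(Y',R')$ is locally a quotient of a normal crossing pair. Take a finite cover of $Y'$ that factors locally through these charts. The reflexive pullback of $\Omega_{Y'}(\log R')$ gives a locally free modification $\cV$ on an alteration $Y_1$. The divisor $B(\cV)$ lies over $R$, so $B(\cV)\preceq C\om_t$ by Corollary \ref{cor-prime}. Let $A'$ be ample on $Y'$, and put $S=\xi^{\nu-1}A'^{m-1}$.

\begin{lemma}
If a prime divisor $E\subset Y_1$ satisfies $E\xi S=0$, then the $S$-slopes of $\cV|_E$ are nonnegative.
\end{lemma}

\begin{proof}
Let $E'$ be the image of $E$ in $Y'$. If $E'$ has codimension at least three, then $ES=0$. If it has codimension two, then $ES$ is represented by fibres over general points of $E'$, on which $\cV$ is trivial.

Otherwise $E'$ is a component of $R'$, by the definition of $R$. In codimension one on $E'$, the bundle $\cV|_E$ is an extension of $\cO$ by the pullback of the orbifold cotangent sheaf of $E'$ with its different. Add to the different a general boundary in an ample $\Q$-class close to $2H+M\xi$. By Lemma \ref{lem-mmp}(2) and \cite{CP}, the quotients of $\cV|_E$ have degree at least $-C(H+M\xi)ES=-CHES$. Let $H\to0$.
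\end{proof}

For $t=2^{-j}$ take $\cN_j\subset\cV\cap\Omega$ from Lemma \ref{lem-barrier}, with twist $C\om_t$. Let $\cH$ be their sum over $j_0\le j\le j_1$. We have $\om_t^2S=O(t^{1-2m/n})$, and this is summable because $m<n/2$. Lemmas \ref{lem-chain} and \ref{lem-compare} give
$$e(\cV)S\le C\,2^{-j_0(1-2m/n)}+\sum b_Em_E.$$
Here $\sum b_EE$ is the normalized pushforward of $B(\cH,\cV)$ to $Y_1$, since divisors exceptional over $Y_1$ contribute nothing.

Fix $j_0$ and let $j_1\to\infty$. Only finitely many $E$ occur. If $E\xi S=0$, we can take $m_E=0$. Otherwise $b_E\to0$, because $b_EE\xi S\le C\om_t\xi S=O(t^{1-m/n})$ for $t=2^{-j_1}$. Letting $j_0\to\infty$, we get $e(\cV)S\le0$.

On a common resolution $Y$ of $X$ and $Y'$ that is an isomorphism over $X\setminus R$, put $\om=t^{-m/n}(\xi+tA')$. With Lemma \ref{lem-top}, we have shown that $e(\cV)\om^{n-2}\le Ct^{2m/n}$. Both $K_Y$ and $B(\cV)$ lie over $R$, and $R\xi^\nu\equiv0$, so their degrees tend to zero. Thus $(\om_t)$ is almost flat, hence anchored.

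\subsection{Numerical dimension $n/2$: a common modification}
Assume from now on that $\nu=m=n/2$. Put $x=t^{-1/2}\xi$ and $y=t^{1/2}A$, so that $\om:=\om_t=x+y$. By Lemma \ref{lem-top}, the numbers $c_2(X)x^ky^{n-2-k}$ are bounded, and tend to zero unless $k=m-1$.

Different surface classes will require different modifications. The next proposition replaces them with a single one.

\begin{proposition}\label{prop-common}
Given $0<\delta<1$ and $\lambda\ge1$, there is $\tau_0$ such that the following holds for small $t$. Let $\om'$ be a normalized ample class on $X$ with $\lambda\om-\om'$ nef. Consider finitely many products $S=H_1\cdots H_{n-2}$ with $H_j$ and $C\om-H_j$ nef. For each of them let $\cH_S\subset\Omega$ be a modification such that, for some $\sigma$,
$$B(\cH_S)\preceq\sigma\om,\qquad(\tau_0+\sigma)\deg B(\cH_S)\le\delta.$$
Then there is a modification $\cE$ with $B(\cE)\preceq C\om'$ and $\deg B(\cE)\le\delta$, such that for all these $S$,
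$$e(\cE)S\le e(\cH_S)S+C\sqrt\delta.$$
\end{proposition}

\begin{proof}
\emph{Step 1: the choice of $\cE$.}
For $2^L\ge\lambda$, let $\cN_L$ be the sum of the subsheaves given by Lemma \ref{lem-nef} for $\om'$ and for the classes $2^ux+2^{-u}y$, with $u\in\Z$ and $|u|\le L$. After a blow-up it is a locally free quotient of their direct sum. With $\tau_L=C2^L$, the twists of $\cN_L$ and $(\cN_L^+)^*$ by $\tau_L\om$ are nef. Put $G_L=B(\cN_L,\cN_L^+)=nB(\cN_L)$. Then
\begin{equation}\label{eq-G}
C\tau_L\om-G_L\text{ is nef},\qquad G_L\preceq C\om,\qquad G_L\preceq C\om',\qquad\deg G_L\le C/\tau_L.
\end{equation}
For the last bound, estimate $G_Lx^ky^{n-1-k}$ using $u=L$ if $k\ge m$, and $u=-L$ if $k<m$.

Let $L$ run through $C/\delta$ consecutive values, and let $\tau_0$ be the largest $\tau_L$. Put all sheaves on one alteration, perturb $\om$ and the $H_j$ to rational ample classes there, and pass to the cover of Lemma \ref{lem-langton}. Let $\cE_L$ minimize $\Phi_{\tau_L}$ between $\cN_L$ and $\cN_L^+$, with minimum $\phi_L$. Then $-C\le\phi_L\le c_2(X)\om^{n-2}\le C$. Since $\cE_L$ is a competitor at level $L-1$,
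$$\phi_{L-1}\le\phi_L-\tau_L\deg B(\cE_L).$$
So $\tau_L\deg B(\cE_L)\le\delta$ for some $L$. We fix this $L$ and drop it from the notation. Note that $B(\cE)\le G=\sum g_EE$.

\smallskip
\emph{Step 2: slopes for other polarizations.}
Fix $S$. Put $S_j=H_1\cdots H_j\om^{n-2-j}$ and $d_j=E\om S_j$. Let $\rho_jd_j$ be the largest absolute value of an $S_j$-slope of $\cE|_E$. We claim that
\begin{equation}\label{eq-U}
U_j:=\sum_Eg_E\rho_j^2d_j\le C\tau.
\end{equation}
For $j=0$ this follows from Lemma \ref{lem-langton} and \eqref{eq-G}.

To pass from $j$ to $j+1$, put $H=H_{j+1}$ and $\Sigma=H_1\cdots H_j\om^{n-3-j}$. Use the form $(\alpha,\beta)=\alpha\beta\Sigma$ on $E$, for which $(\om,\om)=d_j$ and $(\om,H)=d_{j+1}$. Put $\Theta=C\rho_j^2d_j+e(\cE)E\Sigma$. By Bogomolov's inequality and the Hodge index theorem, $\Theta\ge0$. Moreover each Harder--Narasimhan factor of $\cE|_E$ for $\om$ has discriminant at most $C\Theta$, and its first Chern class has squared Hodge norm at most $C\Theta$. So its $H$-slope has absolute value at most $Cd_{j+1}\sqrt{\Theta/d_j}$.

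Move the polarization along the segment from $\om$ to $H$. When a factor ceases to be semistable, say just after $H'$, split it into semistable pieces of the same $H'$-slope. This happens fewer than $n$ times. By Bogomolov's inequality, the pieces again have discriminants at most $C\Theta$, and $c_1/\rk$ changes by a class $\kappa$ with $(\kappa,H')=0$ and $-(\kappa,\kappa)\le C\Theta$. Hence
$$|(\kappa,H)|\le C\sqrt\Theta\,\frac{(H,H')}{\sqrt{(H',H')}}\le C\sqrt\Theta\,\frac{(H,\om)}{\sqrt{(\om,\om)}}.$$
We end with a filtration by $H$-semistable sheaves, and conclude that $\rho_{j+1}^2d_j\le C\Theta$. As $d_{j+1}\le Cd_j$, summing over $E$ gives $U_{j+1}\le C(CU_j+e(\cE)G\Sigma)$.

By \eqref{eq-bog}, the class $\bar e=e(\cE)+C\om^2$ is nonnegative on all products of nef classes. By \eqref{eq-G},
$$e(\cE)G\Sigma\le\bar eG\Sigma\le C\tau\,\bar e\,\om^{n-2}\le C\tau.$$
This proves \eqref{eq-U}.

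\smallskip
\emph{Step 3: comparison.}
Put $\cH=\cH_S+\cN$. Apply Lemma \ref{lem-compare} to $\cH_S\cap\cN\subset\cN$, with $m_E=\tau E\om S$. With \eqref{eq-submod}, this gives $e(\cH)S\le e(\cH_S)S+C\delta$.

Write $B(\cE,\cH)=\sum b_EE$. It is at most $G$, and its degree is at most $2\delta/\tau$. Apply Lemma \ref{lem-compare} to $\cE\cap\cH\subset\cE$ and to $(\cE+\cH)^*\subset\cE^*$, with $D=C\om$. Adding the results and using \eqref{eq-submod}, we get
$$e(\cE)S\le e(\cH)S+\sum b_E\rho_{n-2}d_{n-2}+C\delta.$$
By Cauchy--Schwarz and \eqref{eq-U}, the sum is at most $C(\delta/\tau)^{1/2}\tau^{1/2}$.
\end{proof}

\subsection{Numerical dimension $n/2$: conclusion}
Let $V\subset N^1(X)$ be the smallest rational subspace containing $\xi$. Every curve of degree zero on $\xi$ has degree zero on $V$. Put
$$Q(\alpha)=\xi^m\alpha^m,\qquad h(\alpha,\beta)=\xi^mA^{m-2}\alpha\beta,\qquad W=\ker h.$$
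The form $h$ is nondegenerate on $N^1(X)/W$, with exactly one positive direction.

For $w\in W$, the product of $\xi^mw$ with any $m-1$ divisor classes vanishes. To see this, split one factor of $A^{m-2}$ as a sum of two ample classes, so that $h=h'+h''$. Then $h'(w,A)=h''(w,A)=0$. By the Hodge index theorem, $h'(w,w)$ and $h''(w,w)$ are nonpositive. Their sum is zero, so $w\in\ker h'$. Replace the factors one at a time. In particular, $Q$ descends to $N^1(X)/W$.

\begin{lemma}\label{lem-segment}
Let $\beta\in V$ and $\alpha_s=(1-s)A+s\beta$. Suppose that $Q(\alpha_s)>0$ on $[0,s_1]$, where $s_1\le1$. Then $\alpha_{s_1}+M\xi$ is nef and big for $M\gg0$, and ample if $s_1<1$.
\end{lemma}

\begin{proof}
A big class is negative on only finitely many extremal rays, by the cone theorem. If it is nonnegative on the $\xi$-trivial curves, adding a large multiple of $\xi$ therefore makes it nef. This applies to $\alpha_s+M\xi$ whenever it is big. If $s<1$, it still applies after subtracting a small multiple of $A$.

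If $P=\alpha_s+M\xi$ is nef, then $(\xi+tP)^n/((\xi+tP)^{n-1}A)\ge ct$ for small $t$, with $c$ uniform on $[0,s_1]$. By Siu's inequality, $\alpha_s-cA+M'\xi$ is big for some $M'$. So we can increase $s$ by a fixed amount, and reach $s_1$ in finitely many steps.
\end{proof}

There are three cases.

\smallskip
\noindent\emph{Case 1: $V\subset W$.}
For $\om_t$, the Hodge norm of $\xi$ is $O(t^{1/2})$, and the Hodge norm is bounded on $W$. By Kronecker's theorem, the integral points of $V$ within any given distance of $\R\xi$ span $V$. So there is a sequence of integral bases of $V$ whose Hodge norms tend to zero. They are negligible by Corollary \ref{cor-hodge}. By Proposition \ref{prop-line} and Lemma \ref{lem-contract}, all of $V$ is killed by a birational contraction. The nef class $\xi$ is then zero, so this case does not occur.

\smallskip
\noindent\emph{Case 2: some $\beta\in V$ is independent of $A$ modulo $W$.}
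The form $h$ is indefinite on the plane spanned by $A$ and $\beta$. After a possible change of sign of $\beta$, we have $h(\alpha_s,\alpha_s)<0$ for some $0<s<1$. By Lemma \ref{lem-segment}, $Q(\alpha_s)$ has a first zero before that point. Call the corresponding class $\alpha$.

For each $a>0$, the class $\alpha+aA$ is a positive multiple of an earlier $\alpha_s$. So we can choose $P=\alpha+aA+M\xi$ with $P-aA/2$ ample. Let $r$ be the least $j$ with $\xi^m\alpha^{m-j}A^j\ne0$. Since $h(\alpha,A)>0$, we have $1\le r\le m-1$. For small $a$,
$$Q(P)\asymp a^r,\qquad\xi^mP^{m-j}A^j=O(a^{r-j})\quad(j<r).$$

Fix a small $b>0$. Put $\delta=b^{2r}$ and $\lambda=C/b$, and take $\tau_0$ from Proposition \ref{prop-common}. We next choose $a\ll\min(b,1/\tau_0)$, and finally $t$ small. Put $p=t^{1/2}P$. Then $C\om-p$ is nef, with $C$ independent of $a$. Let $\om'$ be the normalization of $x+p+by$, whose volume is comparable to $b^r$.

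Apply Lemmas \ref{lem-nef} and \ref{lem-chain} to the classes
$$D_u=Ca^{-r/n}(2^ux+2^{-u}p),\qquad|u|\le L,\qquad2^L\asymp a^{-n-2}.$$
We get $\cH\subset\Omega$ with $B(\cH)\preceq Ca^{-1}\om$. As in \eqref{eq-G}, and since $2p-ay$ is nef, $\deg B(\cH)\le Ca^{-n}2^{-L}\le Ca^2$. For $S=x^{m-1}p^{m-1-j}y^j$ with $j<r$, we have $D_u^2S\le Ca^{r-j-r/m}\le Ca^{1/m}$. Hence
$$e(\cH)S\le Ca^{1/m}\log(1/a)\le\delta.$$

Apply Proposition \ref{prop-common} to all monomials $S$ in $x,p,y$. Take $\cH_S=\cH$ for those just considered, and $\cH_S=\Omega$ for the others. If the exponent of $x$ is not $m-1$, then $c_2(X)S\to0$ as $t\to0$. The remaining monomials have $c_2(X)S\le C$, and occur in $(x+p+by)^{n-2}$ with coefficient $O(b^r)$. The resulting modification satisfies
$$B(\cE)\preceq C\om',\qquad B(\cE)\om'^{n-1}\le Cb^r,\qquad e(\cE)\om'^{n-2}\le Cb^{-r(n-2)/n}b^r=Cb^{2r/n}.$$
As $b\to0$, the classes $\om'$ form an almost flat sequence, hence an anchored one. They are the normalizations of $\xi+t(P+bA)$, and we may arrange that $t(P+bA)\to0$.

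\smallskip
\noindent\emph{Case 3: the image of $V$ modulo $W$ is the line spanned by $A$.}
Write $\beta\equiv l(\beta)A$ modulo $W$, for $\beta\in V$. By Lemma \ref{lem-segment}, if $l(\beta)>0$ then $\beta+M\xi$ is nef and big for $M\gg0$. By Lemma \ref{lem-top} and Miyaoka's inequality, the multilinear form $c_2(X)\xi^{m-1}\beta_1\cdots\beta_{m-1}$ on $V$ is nonnegative when all $l(\beta_j)>0$. It is therefore equal to $\kappa\prod l(\beta_j)$ for a constant $\kappa$.

If $\kappa=0$, take a nef and big class $P\in V$. The normalizations of $\xi+tP$, with $\cE=\Omega$, show that $(\om_t)$ is almost flat. So assume $\kappa\ne0$. Then
$$\beta\longmapsto\frac{\xi^m\beta^m}{c_2(X)\,\xi^{m-1}\beta^{m-1}}$$
is a nonzero multiple of $l$. The same expression is a linear form on $V_\CC$ when $\xi$ is replaced by any conjugate under $\Aut(\CC)$. These conjugates span $V_\CC$, and the expression is symmetric in any two of them. It thus extends uniquely to a symmetric bilinear form $q$ on $V_\CC$. By uniqueness $q$ is rational. The form $q(\xi,\cdot)$ is a nonzero multiple of $l$, so $\xi$ is isotropic and the radical of $q$ lies in $W$.

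\begin{lemma}\label{lem-dioph}
Let $\Lambda$ be a lattice with a nondegenerate integral form $q$. Let $\xi,\eta\in\Lambda_\R$ be isotropic with $q(\xi,\eta)\ne0$, and suppose that $\xi$ lies in no proper rational subspace. Let $g_u$ act by $e^{-u}$ on $\xi$, by $e^u$ on $\eta$, and trivially on their orthogonal. Then there are $C$ and $u_i\to\infty$ such that, for each $k$ and all large $i$, the lattice $g_{u_i}\Lambda$ has a point within distance $C$ of $k(\xi+\eta)$.
\end{lemma}

\begin{proof}
Suppose that $g_{u_i}\Lambda$ converges to a closed subgroup with identity component $I$. The form $q$ makes $g_u\Lambda$ commensurable with its dual, with fixed index. By duality the limit spans $I^\perp$. So it suffices to find a sequence for which $I$ is orthogonal to $\xi$ and $\eta$. If the shortest vector of $g_u\Lambda$ does not tend to zero, we can arrange that $I=0$. Assume that it does.

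Fix a small $\eps_0>0$. Let $d(u)$ be the minimum of $\log(\eps_0^{-\rk\Lambda'}\operatorname{covol}g_u\Lambda')$ over all sublattices $\Lambda'$. This function is Lipschitz. The span of a minimizer contains all lattice vectors shorter than $\eps_0$. By Minkowski's theorem it is spanned by lattice vectors of length $O(\eps_0)$, so it is totally isotropic.

Suppose that $I\not\perp\xi$. A totally isotropic space containing $I$ is not orthogonal to $\xi$, and so does not contain $\xi$. Thus $g_L$ expands its volume by at least $ce^L$, uniformly over such spaces. Applying this to the minimizer at time $u_i+L$, we get
$$d(u_i+L)\ge d(u_i)+L-C$$
for each $L$ and all large $i$. Likewise $I\not\perp\eta$ implies $d(u_i-L)\ge d(u_i)+L-C$.

Both situations occur for suitable sequences. Indeed, follow a vector of very small length $\delta$ forward or backward in time until its length is $\sqrt\delta$. This is possible going forward because no nonzero vector of $\Lambda$ is orthogonal to $\xi$, and going backward because $\Lambda$ is discrete. The direction of the vector is then close to $\eta$, respectively $\xi$.

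So $d$ has arbitrarily large rises and falls at arbitrarily late times. Let $u_i$ maximize $d$ between the start of a rise and the end of a later fall, both of size tending to infinity. Then $d(u_i\pm L)\le d(u_i)$ for each $L$ and all large $i$. For this sequence $I$ is orthogonal to $\xi$ and $\eta$.
\end{proof}

Choose an isotropic $\eta\in V$ with $l(\eta)=1$. Apply the lemma to $V$ modulo the radical of $q$, with $t=e^{-2u_i}$. The radical is rational, so lattice points can be lifted to $V$ at the cost of a bounded error in $W$. The classes $t^{-1/2}\xi$ and $t^{1/2}\eta$ have bounded Hodge norm for $\om_t$, as do bounded elements of $W$. Also $\eta-A\in W$. For each fixed $k$ we thus get integral classes $H$ with $\|H-k\om_t\|\le C$, where $C$ does not depend on $k$.

By Corollary \ref{cor-hodge}, $k\om_t\preceq H+D$ with $D$ effective of degree at most $C$. Let $\rho$ be the Picard number. Write $D=D_1+D_2$, where $D_1$ collects the components of degree less than $\theta/(\rho+1)$. There are at most $\rho$ of them, by Lemma \ref{lem-contract}. By Corollary \ref{cor-prime}, $D_2\preceq C\om_t$. For a fixed $k>C$, the integral class $H+\lceil D_1\rceil$ is therefore big and of bounded degree. So $(\om_t)$ is anchored.

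\section{Proof of the main results}

\begin{proof}[Proof of Theorems \ref{thm-anchor} and \ref{thm-main}]
Section \ref{sec-rays} proves Theorem \ref{thm-anchor} for every numerical dimension. Proposition \ref{prop-crit} then gives Theorem \ref{thm-main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-quot}]
Let $\Gamma$ be the automorphism group of the product pair, and let $G\subset\Gamma$ be finite. Since $H^1(\cO_{X_j})=0$, the nef cone of the product is the direct sum of the nef cones of the factors. By Theorem \ref{thm-main} and \cite[Theorem 1.4]{Gac}, the $\Gamma$-translates of a rational polyhedral cone $\Pi$ cover the ample cone.

Suppose that $\gamma\Pi$ contains a $G$-invariant ample class. Then $\gamma^{-1}G\gamma$ fixes an ample class in $\Pi$. By the Siegel property \cite[Theorem 3.8]{Loo}, there are finitely many possibilities for its action on $N^1$. So it fixes one of finitely many integral ample classes $H$. The stabilizer $\Gamma_H$ is an algebraic group that acts on $N^1$ through a finite quotient. There are finitely many homomorphisms $G\to\Gamma_H$ up to conjugation. Hence $\gamma$ lies in one of finitely many double cosets $C_\Gamma(G)\gamma_l\Gamma_H$, where $C_\Gamma(G)$ is the centralizer.

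It follows that the invariant ample cone is covered by the $C_\Gamma(G)$-translates of finitely many rational polyhedral cones $\gamma\Pi\cap(N^1)^G$. This cone is the ample cone of the quotient, and $C_\Gamma(G)$ acts on the quotient pair. Looijenga's criterion concludes.
\end{proof}

\end{document}
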